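\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fr}{\mathfrak}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

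\begin{document}

\title{Equidistribution of expanding translates of curves of low regularity under products of $\SO(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=\prod_i\SO(n_i,1)^\circ$ act with a dense orbit on a finite volume space $G/\Gamma$. We give a necessary and sufficient condition for the translates of a curve by a diagonal flow with arbitrary positive weights to equidistribute. It holds for all $C^{1,\alpha}$ curves whose components have nonzero derivative almost everywhere, and even when the derivative has only a logarithmic modulus of continuity. It fails for $C^1$ curves. For the class of finite volume hyperbolic manifolds we find the exact threshold: the criterion is valid for all such curves of class $C^{1,\omega}$ if and only if $\omega$ satisfies the Dini condition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Expanding translates of curves}
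Let $H=H_1\times\dots\times H_k$, where $k\ge1$, $H_i=\SO(n_i,1)^\circ$ and $n_i\ge2$. Put $\E=\prod_i\R^{n_i-1}$, and let $u:\E\to U$ and $u^-:\E\to U^-$ parametrize the standard opposite horospherical subgroups of $H$. For $\bt\in\R^k$ let $a(\bt)$ be the diagonal element with
\[a(\bt)u(\xi)a(-\bt)=u(e^{t_1}\xi_1,\dots,e^{t_k}\xi_k).\]
Fix weights $\eta\in(0,\infty)^k$ and put $A=\{a(t\eta):t\in\R\}$.

Let $G$ be a Lie group containing $H$, let $\Gamma$ be a lattice in $G$, and let $\mu_G$ be the invariant probability measure on $X=G/\Gamma$. Let $x\in X$ have a dense $H$-orbit. We may and do assume that $G$ is connected and $x=e\Gamma$. The translates of a curve $\varphi=(\varphi_1,\dots,\varphi_k):I\to\E$, defined on a compact interval, \emph{equidistribute} if
\begin{equation}\label{eq:equi}
\lim_{t\to\infty}\frac1{|I|}\int_I f\big(a(t\eta)u(\varphi(s))x\big)\,ds=\int_Xf\,d\mu_G\qquad\text{for all }f\in C_c(X).
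\end{equation}

\begin{problem}
Which curves satisfy \eqref{eq:equi}, and how much smoothness is needed for the answer to depend only on algebraic obstructions?
\end{problem}

\subsection{Main results}
Let $\cL$ be the set of closed connected subgroups $L\subset G$ such that $L\cap\Gamma$ is a lattice in $L$ and the subgroup generated by the Ad-unipotent one-parameter subgroups of $L$ is ergodic on $L/L\cap\Gamma$. This set is countable \cite{R1}. For $L\in\cL$ put
\[\Sigma_L=\{\xi\in\E: A\subset hu(\xi)\,L\,(hu(\xi))^{-1}\text{ for some }h\in U^-\}.\]
If $\xi\in\Sigma_L$, the forward $A$-trajectory of $u(\xi)x$ is asymptotic to the closed $A$-invariant set $hu(\xi)Lx$.

A \emph{modulus} is a nonzero, continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. A $C^1$ curve $\varphi$ is of class $C^{1,\omega}$ if $|\varphi'(s)-\varphi'(s')|\ll\omega(|s-s'|)$. It is \emph{regular} if $\varphi_i'(s)\ne0$ for every $i$ and almost every $s$.

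\begin{theorem}\label{thm:main}
There is $p=p(G,\Gamma,H)$ with the following property. Let $\varphi$ be a regular curve of class $C^{1,\omega}$, and assume one of the following:
\begin{enumerate}
\item[(a)] $\omega(r)=(\log1/r)^{-p}$ for small $r$;
\item[(b)] $\omega$ is Dini and $X$ is compact;
\item[(c)] $\omega$ is Dini and $G=H=\SO(n,1)^\circ$.
\end{enumerate}
Then, for any weights $\eta$, \eqref{eq:equi} holds if and only if
\begin{equation}\label{eq:crit}
|\{s\in I:\varphi(s)\in\Sigma_L\}|=0\qquad\text{for every }L\in\cL\setminus\{G\}.
\end{equation}
\end{theorem}

Case (a) includes every regular $C^{1,\alpha}$ curve, for every $\alpha>0$. The next theorem shows that $C^1$ is not enough, that $p$ cannot in general be taken $\le1$, and that the Dini condition in (c) cannot be weakened at all.

\begin{theorem}\label{thm:sharp}
Let $G=H=\PSL_2(\mathbb C)\cong\SO(3,1)^\circ$ and $\Gamma=\PSL_2(\Z[i])$. For every modulus $\omega$ that is not Dini, there is a curve $\varphi:[0,1]\to\mathbb C$ of class $C^{1,\omega}$ with nowhere vanishing derivative such that $\varphi^{-1}(\Sigma)$ is null for every circle or line $\Sigma$, but \eqref{eq:equi} fails. This curve satisfies \eqref{eq:crit}.
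\end{theorem}

The criterion has a geometric form that does not mention $G$ or $\Gamma$.

\begin{corollary}\label{cor:geom}
Let $\varphi$ be a regular $C^{1,\alpha}$ curve. Then \eqref{eq:equi} holds for all triples $(G,\Gamma,x)$ as above if and only if:
\begin{enumerate}
\item[(i)] $\varphi_i^{-1}(\Sigma)$ is null for every $i$ and every sphere or affine hyperplane $\Sigma\subset\R^{n_i-1}$;
\item[(ii)] $\{s:\varphi_j(s)=M\varphi_i(s)\}$ is null whenever $i\ne j$, $n_i=n_j$, $\eta_i=\eta_j$, and $M$ is a M\"obius transformation.
\end{enumerate}
If \textup{(i)} holds and the sets in \textup{(ii)} are null for all $i\neq j$ with $n_i=n_j$, then the translates by $a(\bt)$ equidistribute as $\min_it_i\to\infty$ in any manner.
\end{corollary}

\begin{remark}
We do not know whether the Dini condition suffices for every $X$. For general noncompact $X$ there remains a gap between the exponent $p$ in Theorem \ref{thm:main} and the exponent $1$ excluded by Theorem \ref{thm:sharp}.
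\end{remark}

\subsection{Related results}
For $G=H=\SO(n,1)$, Shah proved equidistribution for analytic curves \cite{S1} and then for $C^n$ curves \cite{S2}. L.~Yang \cite{Y} treated analytic curves for $H=\SO(n,1)^k$ and general $G$. He assumed that for some $s_0$ the componentwise inverse $(\varphi(s)-\varphi(s_0))^{-1}$ is defined almost everywhere and lies in no affine hyperplane. This implies (i) and (ii), since inversions centred on the curve turn the spheres and M\"obius graphs containing it into affine subspaces. P.~Yang \cite{PY} treated analytic curves for general semisimple groups.

The closest result is due to Shin \cite{Sh}. In the present setting, Shin proves \eqref{eq:equi} for regular curves of class $C^l$, with $l\ge2\max_i\eta_i/\min_i\eta_i$, that avoid countably many products of M\"obius embedded spheres almost everywhere. Theorem \ref{thm:main} contains that statement and replaces $C^l$ by a condition just above $C^1$, independent of the weights. Both \cite{S2} and \cite{Sh} also treat shrinking arcs, which we do not consider. Khalil \cite{Kh} studied non-divergence, and the dimension of the set of divergent trajectories, for $C^{1+\eps}$ curves in quotients of products of $\SO(n,1)$, by comparing the curve with its tangent $\mathrm{SL}_2$.

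We borrow three further ideas. The twist by the centralizer in \S\ref{sec:nd} is from \cite{S1}. Equalizing the weights step by step, and the final passage to a quotient, go back to \cite{Y}. Our basic lemma is a quantitative three-point version of the $\mathrm{SL}_2$ lemma of Shah and L.~Yang \cite[Lemma 4.1]{SY}.

\subsection{Outline of the proof}
The proofs in \cite{S2,Sh} replace the curve by a single Taylor polynomial on each short arc, and this is what consumes derivatives. We use only tangent lines, but at all scales.

By linearization, a failure of equidistribution produces a vector $w$, from a discrete set, which at a late time is bounded and almost fixed by the $\mathrm{SL}_2$ of the tangent line. We follow $w$ backwards in time. Either it was almost fixed from the start, which leads to an obstruction $\Sigma_L$, or it was \emph{captured} at some time $\sigma$. Geometrically, a capture means that the curve follows a small circle tangent to it. The basic lemma shows that a given vector is captured at time $\sigma$ on a proportion of about $\omega(e^{-\sigma})$ of an arc of length $e^{-\sigma}$. These proportions are summable exactly when $\omega$ is Dini.

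There are two further difficulties. First, many vectors compete for capture when the trajectory is in a cusp, and captures can themselves cause escape of mass. We control both effects in one induction on time. Second, with unequal weights the factors stop expanding at different times. We carry information from one phase to the next using Poincar\'e recurrence.

\subsection{Organization of the paper}
Unipotent invariance and non-divergence are proved in \S\ref{sec:nd}, and linearization is carried out in \S\ref{sec:lin}. Both use the basic lemma, which is proved in \S\ref{sec:basic}. Normal subgroups are handled in \S\ref{sec:normal}. In \S\ref{sec:hyp} we treat case (c) and prove Theorem \ref{thm:sharp}. The remaining proofs are completed in \S\ref{sec:end}.

\begin{notation}
We write $\omega_\sigma=\omega(e^{-\sigma})$ and $\pi(g)=g\Gamma$. Implied constants may depend on $G,\Gamma,H$ and the curve. They never depend on $\bt$, on times, on vectors, or on the parameter $\rho$ below.
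\end{notation}

\section{Unipotent invariance and non-divergence}\label{sec:nd}

\subsection{Preliminaries}
Let $Z$ be the centralizer in $H$ of all $a(\bt)$, put $P^-=ZU^-$, and define $z\cdot\xi$ by $zu(\xi)z^{-1}=u(z\cdot\xi)$. We identify $\xi$ with $P^-u(\xi)$, so that $H$ acts on the right by M\"obius maps. Put $\xi^{-1}=(\xi_i/|\xi_i|^2)_i$. We normalize $u^-$ so that, whenever the inverses exist,
\begin{equation}\label{eq:mob}
u(\xi)z\in P^-u(z^{-1}\cdot\xi),\qquad u(\xi)u^-(\zeta)\in P^-u\big((\xi^{-1}+\zeta)^{-1}\big).
\end{equation}

To prove equidistribution it is enough to treat short intervals on which no $\varphi_i'$ vanishes. We therefore assume that $|I|\le1$, that $\varphi$ is bi-Lipschitz, and that there are unit vectors $\be=(\be_1,\dots,\be_k)$ and a map $z:I\to Z$, with modulus of continuity $O(\omega)$, such that $z(s)\cdot\varphi'(s)=\be$.

For $S\subset\{1,\dots,k\}$ let $\be_S$ be $\be$ with the components outside $S$ set to zero, and let $b_S(t)=a(t\mathbf 1_S)$. The groups $u(\R\be_S)$ and $u^-(\R\be_S)$ generate a group $Q_S\cong\PSL_2(\R)$ containing $b_S(\R)$.

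Given $\bt\in(0,\infty)^k$, let $\bt\wedge\tau=(\min(t_i,\tau))_i$. For a vector $v$ in a representation of $H$, put
\[g_\tau(s)=z(s)a(\bt\wedge\tau)u(\varphi(s)),\qquad y_\tau(s)=g_\tau(s)x,\qquad v_\tau(s)=g_\tau(s)v .\]
The numbers $t_i$ cut $[0,\max t_i]$ into closed intervals, which we call \emph{phases}. In a phase $[\tau',\tau'']$ we put $S=\{i:t_i\ge\tau''\}$ and $b=b_S$. For $\sigma\le\sigma+T$ in the phase,
\[g_{\sigma+T}(s)=b(T)g_\sigma(s).\]

A \emph{$\sigma$-interval} is a subinterval of $I$ whose length lies in $[e^{-\sigma}/2,e^{-\sigma}]$. For large $\sigma$ we can partition $I$ into $\sigma$-intervals. If $s,s'$ lie in one $\sigma$-interval and $r=e^\sigma(s'-s)$, then
\begin{equation}\label{eq:local}
g_{\sigma+T}(s')=h_1h_2\,b(T)u(\xi)g_\sigma(s),\qquad |\xi-r\be_S|\ll|r|\omega_\sigma .
\end{equation}
Here $\xi$ is supported on $S$, $h_1=z(s')z(s)^{-1}$ is within $O(\omega_\sigma)$ of the identity, and $h_2$ lies in a fixed compact subset of $\prod_{i\notin S}H_i$. If $e^T\omega_\sigma\le1$, replacing the curve by its tangent line gives
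\begin{equation}\label{eq:line}
g_{\sigma+T}(s')=h\,u(r\zeta)g_{\sigma+T}(s),\qquad d(h,e)\ll e^T\omega_\sigma,
\end{equation}
where $\zeta\in\E$ does not depend on $s'$.

We will use one finite dimensional representation $V$, the sum of $\bigwedge\fr g$ and the representation $V_\infty$ of Lemma \ref{lem:height}. Give it a Euclidean norm for which the $a(\bt)$ are self-adjoint and each $Q_S$ is closed under adjoints. Let $\Lambda\ge1$ bound the absolute values of the weights of all $b_S$; these weights are integers. In a given phase, let $V^0$ be the space of $Q_S$-fixed vectors and $q$ the orthogonal projection onto its complement. Then $q$ commutes with $Q_S$ and with $H_i$ for $i\notin S$. Along a phase, for fixed $s$,
\begin{equation}\label{eq:path}
(1-q)v_\sigma(s)\text{ is constant, and }\log\|qv_\sigma(s)\|\text{ is $\Lambda$-Lipschitz in }\sigma.
\end{equation}
By \eqref{eq:local}, for $s,s'$ in one $\sigma$-interval,
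\begin{equation}\label{eq:move}
\|v_\sigma(s')\|\ll\|v_\sigma(s)\|,\qquad\|qv_\sigma(s')\|\ll\|qv_\sigma(s)\|+\omega_\sigma\|v_\sigma(s)\|.
\end{equation}

\subsection{Unipotent invariance}
Let $B_1,\dots,B_m$ be an ordered partition of $\{1,\dots,k\}$. A sequence of vectors $\bt$ is \emph{adapted} to it if $t_i=\vartheta_j$ for $i\in B_j$, and $\vartheta_j-\vartheta_{j+1}\to\infty$ for $1\le j\le m$, where $\vartheta_{m+1}=0$. We suppress the index of the sequence. The phases are the intervals $[\vartheta_{j+1},\vartheta_j]$, with $S=S_j:=B_1\cup\dots\cup B_j$. Put
\[W_j=u(\R\be_{S_j}),\qquad F_j=Q_{B_1}\cdots Q_{B_j},\qquad F_j'=F_{j-1}W_j,\qquad F_0=\{e\}.\]
After passing to a subsequence, the images of Lebesgue measure on $I$ under $y_{\vartheta_j}$ converge weakly-$*$ to a measure $\nu_j$, for each $j$. Our goal is to show that $\nu_1=|I|\mu_G$.

\begin{lemma}\label{lem:inv}
The measure $\nu_j$ is $W_j$-invariant.
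\end{lemma}
\begin{proof}
For fixed $r$ we have $g_{\vartheta_j}(s+re^{-\vartheta_j})=h\,u(r\be_{S_j})g_{\vartheta_j}(s)$ with $h\to e$ uniformly in $s$, because $t_i-\vartheta_j\to-\infty$ for $i\notin S_j$. Translating $I$ by $re^{-\vartheta_j}$ changes it by a set of measure $o(1)$.
\end{proof}

\subsection{Non-divergence}
The following lemma is proved in \S\ref{sec:basic}. Put $c=1/(2\Lambda)$.

\begin{lemma}[Basic lemma]\label{lem:basic}
Let $v\in V$. Let $\sigma$ be large, let $\sigma\le\sigma+T$ lie in one phase, and let $J$ be a $\sigma$-interval.
\begin{enumerate}
\item For every $T'\ge0$ we have $\sup_{0\le r\le1}\|b(T')u(r\be_S)v\|\gg\|v\|+e^{T'}\|qv\|$. If $e^T\omega_\sigma\le1$ and $s\in J$, then
\[\sup_{s'\in J}\|v_{\sigma+T}(s')\|\gg\|v_\sigma(s)\|+e^T\|qv_\sigma(s)\|.\]
\item For $0<\kappa\le1\le R$, the set of $s\in J$ with $\|v_\sigma(s)\|\le R$, $\|v_{\sigma+T}(s)\|\le R$ and $\|qv_\sigma(s)\|\ge\kappa$ has measure
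\[\ll\big(R\omega_\sigma/\kappa+(Re^{-T}/\kappa)^c\big)|J|.\]
\item Let $S=\{1,\dots,k\}$, and let $V^{\le0}$ be the sum of the nonpositive weight spaces of $b$. Suppose that $s_0$ is a two-sided accumulation point of $\{s:v_0(s)\in V^{\le0}\}$. Then the weight zero component of $v_0(s_0)$ equals $hv_0(s_0)$ for some $h\in U^-$.
\end{enumerate}
\end{lemma}

Given $\cW\subset V$, let $\cC(\sigma,T,\kappa,R)$ be the set of $s$ for which some $w\in\cW$, called a \emph{witness}, satisfies
\[\|w_\sigma(s)\|\le R,\qquad\|w_{\sigma+T}(s)\|\le R,\qquad\kappa\le\|qw_\sigma(s)\|\le e^\Lambda\kappa .\]
We take this set to be empty if $\sigma+T$ lies beyond the phase.

\begin{lemma}\label{lem:last}
Let $\tau_0\le\tau$ lie in one phase, let $\kappa_\sigma\in(0,1]$ be nonincreasing in $\sigma$, and let $0<\theta<e^{-\Lambda}\kappa_\tau$. Suppose that $w\in\cW$ satisfies
\[\|w_\tau(s)\|\le R,\qquad\|qw_\tau(s)\|\le\theta,\qquad\|qw_{\tau_0}(s)\|>\kappa_{\tau_0}.\]
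Then there is $\sigma\in\tau_0+\Z_{\ge0}$ with $\tau-\sigma\ge\Lambda^{-1}\log(\kappa_\sigma/\theta)$ such that $s\in\cC(\sigma,T,\kappa_\sigma,R+e^\Lambda)$ for all $0\le T\le\tau-\sigma$.
\end{lemma}
\begin{proof}
Take the largest $\sigma\le\tau$ in $\tau_0+\Z_{\ge0}$ with $\|qw_\sigma(s)\|>\kappa_\sigma$. The bound on $\tau-\sigma$ follows from \eqref{eq:path}, and it gives $\sigma+1\le\tau$. By maximality and \eqref{eq:path}, $\|qw_{\sigma'}(s)\|\le e^\Lambda\kappa_\sigma$ for all $\sigma'\in[\sigma,\tau]$. The $V^0$-component is constant and has norm at most $R$.
\end{proof}

We need the standard non-divergence estimate in a form that is uniform in the depth $\rho$.

\begin{lemma}\label{lem:height}
There are a representation $V_\infty$ of $G$, constants $C_0,c_0>0$, a continuous function $\delta:X\to(0,1]$ with all sets $\{\delta\ge\rho\}$ compact, and sets $\cW_\rho\subset V_\infty$ for $0<\rho\le1$, such that:
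\begin{enumerate}
\item[(H1)] $\delta(hy)\asymp\delta(y)$, uniformly for $h$ in a compact set.
\item[(H2)] If $\delta(g\Gamma)\ge\rho$, then $\|gw\|\ge1$ for all $w\in\cW_\rho$.
\item[(H3)] For $R\ge1$, at most $C_0\big(R(1+\rho/\delta(g\Gamma))\big)^{C_0}$ vectors $w\in\cW_\rho$ satisfy $\|gw\|\le R$.
\item[(H4)] Let $J$ be a compact interval, $\zeta\in\E$ and $0<\theta\le1$. If $\sup_{r\in J}\|u(r\zeta)gw\|\ge\theta$ for all $w\in\cW_\rho$, then for all $\eps>0$,
\[|\{r\in J:\delta(u(r\zeta)g\Gamma)<\eps\rho\}|\le C_0(\eps/\theta)^{c_0}|J|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ act on the quotient of $\fr g$ by its largest amenable ideal. The image of $\Gamma$ is a lattice in the image of $G$, and $\Gamma$ meets the kernel in a cocompact subgroup \cite[Lemma 6.1]{BQ}. So $X$ maps properly and equivariantly to a finite product of spaces $G'/\Gamma'$, with $G'$ adjoint semisimple without compact factors and $\Gamma'$ irreducible. It suffices to treat each noncompact $G'/\Gamma'$, and then take the minimum of the functions and the union of the sets. Below, $C$ is a large constant.

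Suppose $G'$ has rank at least two. By Margulis' arithmeticity theorem, $\Gamma'$ preserves a lattice $\Delta\subset\fr g'$, and $g\Gamma'\mapsto g\Delta$ is a proper map to a space of lattices. Let $\delta$ be the minimum of $1$ and the length of the shortest nonzero vector of $g\Delta$. Let $\cW_\rho$ consist of the vectors $C\rho^{-j}w$ with $0\ne w\in\bigwedge^j\Delta$, $j\ge1$. By Minkowski reduction, nonzero vectors of $\bigwedge^jg\Delta$ have length $\gg\delta^j$. This gives (H2) and (H3), and (H1) is clear. For (H4) we use \cite[Theorem 2.2]{Kl}, a refinement of \cite{KM}. For a polynomial path of lattices of bounded degree, it says that if the covolume of every rank $j$ subgroup reaches $\rho_1^j$ on $J$, where $\rho_1\le1$, then there is a nonzero vector shorter than $\eps$ only on a proportion $O((\eps/\rho_1)^{c_0})$ of $J$. We apply this with $\rho_1\asymp\theta\rho$.

Suppose $G'$ has rank one. By \cite{GR} there is a $\Gamma'$-invariant set $\cW\subset\bigwedge\fr g'$ with the following property, for a suitable norm. The functions $\log\|gw\|$ are multiples of Busemann functions, and the sets $\{g:\|gw\|<1\}$, indexed by $\pm w$, are disjoint horoballs whose complement is compact modulo $\Gamma'$. Put $\delta=\min(1,\min_w\|gw\|)$ and $\cW_\rho=C\rho^{-1}\cW$. Then (H1) and (H2) are clear. The number of disjoint horoballs meeting a ball of radius $O(1+\log R)$ is at most polynomial in $R$, which gives (H3). In (H4), the sets $\{r\in J:\|u(r\zeta)gw\|<c'\theta\rho\}$ are disjoint and none is all of $J$, for a small constant $c'$. On each of their components we use the fact that a polynomial of bounded degree is less than $\eps$ times its supremum only on a proportion $O(\eps^{c_0})$.
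\end{proof}

\begin{proposition}\label{prop:nd}
There is $\alpha_1$, depending only on $G,\Gamma,H$, such that the following holds in case \textup{(a)} if $p$ is large enough. Let $\tau_0$ be a large time in a phase $[\tau',\tau'']$, let $0<\rho\le1$, and put $E_\rho=\{s:\delta(y_{\tau_0}(s))\ge\rho\}$. There is $E_\rho^*\subset E_\rho$ with $|E_\rho\setminus E_\rho^*|\ll1/\tau_0$ such that for all $\tau\in[\tau_0,\tau'']$ and $s\in E^*_\rho$,
\begin{equation}\label{eq:D}
\|w_\tau(s)\|\ge\tfrac12\quad\text{or}\quad\|qw_\tau(s)\|\ge\tau^{-\alpha_1}\qquad\text{for each }w\in\cW_\rho .
\end{equation}
Moreover $|\{s\in E_\rho^*:\delta(y_\tau(s))<\eps\rho\}|\ll\eps^{c_0}$ for all such $\tau$ and all $\eps>0$. How large $\tau_0$ must be does not depend on $\rho$ or $\bt$.
\end{proposition}
\begin{proof}
Let $D_\tau$ be the set of $s\in E_\rho$ satisfying \eqref{eq:D}. For $\sigma\in[\tau_0,\tau'']$ put $\sigma^*=\max(\tau_0,\sigma-\alpha_1\log\sigma)$.

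\emph{Step 1.} We claim that
\begin{equation}\label{eq:step1}
|\{s\in D_{\sigma^*}:\delta(y_\sigma(s))<\eps\rho\}|\ll\eps^{c_0}.
\end{equation}
Let $J$ be a $\sigma^*$-interval containing some $s\in D_{\sigma^*}$, and put $T=\sigma-\sigma^*$. If $p>\alpha_1$, then $e^T\omega_{\sigma^*}\le1$. Every $w\in\cW_\rho$ satisfies $\|w_{\sigma^*}(s)\|+e^T\|qw_{\sigma^*}(s)\|\ge\frac12$: this follows from (H2) if $\sigma^*=\tau_0$, and from \eqref{eq:D} otherwise. By Lemma \ref{lem:basic}(1), $\sup_{s'\in J}\|w_\sigma(s')\|\gg1$. Now apply \eqref{eq:line}, (H1) and (H4), and sum over a partition of $I$.

\emph{Step 2.} For $\cW=\cW_\rho$, put $T_\sigma=\Lambda^{-1}(\alpha_1-1)\log\sigma$ and $\cC_\sigma=\cC(\sigma,T_\sigma,1/\sigma,1+e^\Lambda)$. We claim that
\begin{equation}\label{eq:step2}
|\{s\in\cC_\sigma:\delta(y_\sigma(s))\ge\rho\sigma^{-2/c_0}\}|\ll\sigma^{-2}.
\end{equation}
Let $J$ be a $\sigma$-interval containing a point of this set. By \eqref{eq:move} and (H3), the points of $J\cap\cC_\sigma$ have $O(\sigma^{2C_0/c_0})$ witnesses in total. By Lemma \ref{lem:basic}(2),
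\[|J\cap\cC_\sigma|\ll\sigma^{2C_0/c_0}\big(\sigma^{1-p}+(\sigma e^{-T_\sigma})^c\big)|J|.\]
The claim follows on choosing first $\alpha_1$ and then $p$ large.

\emph{Step 3.} Call the points of $(\tau_0+\Z_{\ge0})\cap[\tau_0,\tau'']$ grid times. If $s\in E_\rho$ lies in no $\cC_\sigma$ with $\sigma<\tau$ a grid time, then $s\in D_\tau$. Indeed, suppose that $w$ violates \eqref{eq:D}. Its $V^0$-component has norm less than $\frac12$, so $\|qw_{\tau_0}(s)\|\ge\frac12$ by (H2). Lemma \ref{lem:last}, with $\kappa_\sigma=1/\sigma$ and $\theta=\tau^{-\alpha_1}$, then puts $s$ in some such $\cC_\sigma$.

Define $E_\rho^*$ by removing from $E_\rho$, for every grid time $\sigma$, the set in \eqref{eq:step1} with $\eps=\sigma^{-2/c_0}$ and the set in \eqref{eq:step2}. The measure removed is $O(1/\tau_0)$. Let $s\in E_\rho^*$. If $s$ lies in no $\cC_{\sigma'}$ for grid times $\sigma'<\sigma$, then $s\in D_{\sigma^*}$. Hence $\delta(y_\sigma(s))\ge\rho\sigma^{-2/c_0}$, and so $s\notin\cC_\sigma$. By induction $s$ lies in no $\cC_\sigma$, and therefore in every $D_\tau$. The last estimate now follows from \eqref{eq:step1}.
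\end{proof}

\begin{corollary}\label{cor:tight}
In cases \textup{(a)} and \textup{(b)}, for every $\eps>0$ there is $\rho>0$ such that $|\{s:\delta(y_\tau(s))<\rho\}|\le\eps$ for all $\bt$ and $\tau$. In particular each $\nu_j$ has mass $|I|$.
\end{corollary}
\begin{proof}
Case (b) is trivial. In case (a), fix $\tau_0$ so large that the loss $O(1/\tau_0)$ is at most $\eps/2k$. For $\tau\le\tau_0$ the points $y_\tau(s)$ stay in a fixed compact set. After time $\tau_0$, apply Proposition \ref{prop:nd} successively in each of the at most $k$ phases.
\end{proof}

\section{Ratner's theorems and linearization}\label{sec:lin}

In this section and in \S\ref{sec:normal} we assume (a) or (b). Let $F$ be a connected subgroup of $G$ generated by Ad-unipotent one-parameter subgroups. For $L\in\cL$ put
\[N(L,F)=\{g\in G:g^{-1}Fg\subset L\},\]
and fix $0\ne p_L\in\bigwedge^{\dim L}\fr l$. The orbit $\Gamma p_L$ is closed and discrete \cite[Theorem 3.4]{DM}. Let $\cA$ be the space of $v\in\bigwedge^{\dim L}\fr g$ with $v\wedge Y=0$ for all $Y\in\fr f$. Then $g\in N(L,F)$ if and only if $gp_L\in\cA$.

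\begin{theorem}[Ratner \cite{R1,R2}]\label{thm:ratner}
The closure of $Fg\Gamma$ is $gL\Gamma$, where $L$ is the smallest member of $\cL$ containing $g^{-1}Fg$. Every ergodic $F$-invariant probability measure is the $gLg^{-1}$-invariant probability measure on such a set.
\end{theorem}

\begin{theorem}[{Dani--Margulis \cite{DM}; see \cite[Theorem 4.1]{S0}}]\label{thm:lin}
Let $\mathcal K\subset\pi(N(L,F))$ be compact and disjoint from $\pi(N(L',F))$ for all $L'\subsetneq L$ in $\cL$, and let $\eps>0$. There is a compact $\mathcal D\subset\cA$ with the following property. For every neighbourhood $\Phi$ of $\mathcal D$ there is a neighbourhood $\Psi$ of $\mathcal K$ such that, for all $\zeta\in\E$, $g\in G$ and bounded intervals $J$, either
\begin{enumerate}
\item there is $w\in\Gamma p_L$ with $u(r\zeta)gw\in\Phi$ for all $r\in J$, or
\item $|\{r\in J:u(r\zeta)g\Gamma\in\Psi\}|\le\eps|J|$.
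\end{enumerate}
\end{theorem}

We first show that late captures are rare.

\begin{proposition}\label{prop:capture}
Let $p$ be large enough in case \textup{(a)}. There is a continuous nondecreasing function $\mathsf T(\tau)\to\infty$ with $e^{\mathsf T(\tau)}\omega_\tau\to0$ and the following property. Given $L\in\cL$, $0<\kappa\le1\le R$ and $\eps>0$, there is $\tau_*$ such that, whenever $\tau_*\le\tau_0\le\tau$ and $\tau_0,\tau$ lie in one phase, the set of $s$ for which some $w\in\Gamma p_L$ satisfies
\[\|w_\tau(s)\|\le R,\qquad\|qw_\tau(s)\|\le Re^{-\mathsf T(\tau)},\qquad\|qw_{\tau_0}(s)\|>\kappa\]
has measure at most $\eps$.
\end{proposition}
\begin{proof}
Put $\cW=\Gamma p_L$ and $R'=R+e^\Lambda$. Sums over $\sigma$ run over $\tau_0+\Z_{\ge0}$. Constants here may depend on $L,R,\kappa,\eps$.

\emph{Case} (b). Put $\mathsf T(\tau)=\frac12\log(1/\omega_\tau)$. By Lemma \ref{lem:last} with $\kappa_\sigma=\kappa$, the set in question is covered by the sets $\cC(\sigma,\tau-\sigma,\kappa,R')$ with
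\[\tau-\sigma\ge T_0:=\Lambda^{-1}\big(\mathsf T(\tau)-\log(R/\kappa)\big).\]
Since $X$ is compact and $\cW$ is discrete, each $\sigma$-interval has $O(1)$ witnesses. By Lemma \ref{lem:basic}(2), the total measure is $\ll\sum_\sigma\omega_\sigma+e^{-cT_0}$. This tends to $0$ as $\tau_0\to\infty$, by the Dini condition.

\emph{Case} (a). By Corollary \ref{cor:tight} and Proposition \ref{prop:nd}, we can fix $\rho$ such that $|I\setminus E_\rho^*|\le\eps/2$ for all large $\tau_0$. Put
\[\alpha_2=\Lambda\alpha_1,\qquad\alpha_3=\alpha_2+2/c,\qquad\alpha_4=\alpha_2+\Lambda\alpha_3+1,\qquad\mathsf T(\tau)=\alpha_4\log\tau,\]
and take $p\ge\alpha_4+2$. By Lemma \ref{lem:last} with $\kappa_\sigma=\sigma^{-\alpha_2}$, for large $\tau_0$ the set in question is covered by the sets $\cC_\sigma=\cC(\sigma,\alpha_3\log\sigma,\kappa_\sigma,R')$.

Let $J$ be a $\sigma$-interval containing some $s\in E_\rho^*$, and put $T=\alpha_1\log\sigma$. By \eqref{eq:D}, Lemma \ref{lem:basic}(1) and (H4), there is $r\in[0,1]$ such that $b(T)u(r\be_S)y_\sigma(s)$ lies in a compact set depending only on $\rho$. By \eqref{eq:move}, a witness $w$ of any point of $J\cap\cC_\sigma$ satisfies $\|w_\sigma(s)\|\ll1$ and $\|qw_\sigma(s)\|\ll\kappa_\sigma=e^{-\Lambda T}$. Hence
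\[\|b(T)u(r\be_S)w_\sigma(s)\|\ll1 .\]
Since $\cW$ is discrete and $\Gamma$-invariant, there are only $O(1)$ witnesses. Lemma \ref{lem:basic}(2) gives $|J\cap\cC_\sigma|\ll\sigma^{-2}|J|$. Thus $\sum_\sigma|\cC_\sigma\cap E_\rho^*|\ll1/\tau_0$.
\end{proof}

The next proposition moves an obstruction back through one phase.

\begin{proposition}\label{prop:back}
Suppose that $L\in\cL$ and $\nu_j(\pi(N(L,F_j')))>0$.
\begin{enumerate}
\item If $j<m$, then $\nu_{j+1}(\pi(N(L,F_j)))>0$.
\item If $j=m$, then for a set of $s$ of positive measure there is $h\in P^-$ with $hu(\varphi(s))x\in\pi(N(L,F_m))$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may replace $L$ by a minimal subgroup in $\cL$ with the same property. Then there are $\eps>0$ and a compact set $\mathcal K$ as in Theorem \ref{thm:lin}, for $F=F_j'$, with $\nu_j(\mathcal K)>3\eps$. Let $\mathcal D\subset\cA$ be given by that theorem. We work in the phase $[\vartheta_{j+1},\vartheta_j]$ and note two facts.

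First, $b$ normalizes $F_j'$, so $\cA$ is stable under projection to the weight zero space of $b$. Second,
\begin{equation}\label{eq:AV}
gp_L\in\cA\cap V^0\quad\Longrightarrow\quad g\in N(L,F_j).
\end{equation}
Indeed, $gLg^{-1}$ then contains $F_j'$ and is normalized by $Q_{S_j}$, and the $Q_{S_j}$-conjugates of $F_j'$ generate $F_j$.

Define $\tau$ by $\tau+\mathsf T(\tau)=\vartheta_j$, except that we put $\tau=\vartheta_{j+1}$ if this solution is less than $\vartheta_{j+1}$. With $T=\vartheta_j-\tau$, we have $\tau\to\infty$, $T\to\infty$ and $e^T\omega_\tau\to0$ along the sequence.

Let $0<\beta\le1$, let $\Phi$ be the $\beta$-neighbourhood of $\mathcal D$, and let $\Psi$ be given by Theorem \ref{thm:lin}. Partition $I$ into $\tau$-intervals. On each of them, $g_{\vartheta_j}$ is within $o(1)$ of a unipotent orbit segment, by \eqref{eq:line}. Far along the sequence, these segments lie in $\Psi$ for a set of parameters of measure greater than $3\eps$. Intervals in alternative (2) of Theorem \ref{thm:lin} account for at most $\eps$ of this. So there is a set of $s$ of measure greater than $2\eps$, each having a vector $w\in\Gamma p_L$ with $\dist(w_{\vartheta_j}(s'),\mathcal D)\le2\beta$ for all $s'$ in the $\tau$-interval of $s$. By Lemma \ref{lem:basic}(1),
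\begin{equation}\label{eq:end}
\|w_\tau(s)\|+e^T\|qw_\tau(s)\|\le R,
\end{equation}
with $R\ge1$ independent of $\beta$. The weight zero component $\bar w(s)$ of $w_\sigma(s)$ is constant along the phase. Therefore
\begin{equation}\label{eq:wbar}
\dist(\bar w(s),\cA)\le2\beta,\qquad\|q\bar w(s)\|\le Re^{-T}.
\end{equation}

(1) Put $\tau_0=\vartheta_{j+1}$. Far along the sequence, $\|qw_{\tau_0}(s)\|\le\beta$ on a set of $s$ of measure at least $\eps$. This follows from \eqref{eq:end} if $\tau=\tau_0$, and from Proposition \ref{prop:capture} otherwise. For these $s$ we have $\|w_{\tau_0}(s)-\bar w(s)\|\le\beta$, so $y_{\tau_0}(s)$ lies in the closed set
\[Y_\beta=\{g\Gamma:\ \|gw\|\le R+1,\ \dist(gw,\cA)\le3\beta,\ \|qgw\|\le\beta\ \text{ for some }w\in\Gamma p_L\}.\]
By Corollary \ref{cor:tight}, $\nu_{j+1}(Y_\beta)\ge\eps$. Since $\Gamma p_L$ is discrete, \eqref{eq:AV} gives $\bigcap_\beta Y_\beta\subset\pi(N(L,F_j))$. Now let $\beta\to0$.

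(2) In this phase $g_\sigma(s)=b(\sigma)g_0(s)$ does not depend on $\bt$. Apply Proposition \ref{prop:capture} with $\kappa=1$ and the fixed time $\tau_0=\tau_*$. On a set of $s$ of measure at least $\eps$ we get $\|w_{\tau_0}(s)\|\le R+1$. This confines $w$ to a finite set that does not depend on $\beta$ or $\bt$.

Let $\beta\to0$, going further along the sequence at each step. By the reverse Fatou lemma, there are a single $w$ and a set $E$ of positive measure such that each $s\in E$ satisfies \eqref{eq:end} and \eqref{eq:wbar} at infinitely many steps. For $s\in E$ it follows that $w_0(s)\in V^{\le0}$ and $\bar w(s)\in\cA\cap V^0$. All but countably many $s\in E$ are two-sided accumulation points of $E$. For these, Lemma \ref{lem:basic}(3) gives $h\in U^-$ with $hz(s)u(\varphi(s))w=\bar w(s)$. Now apply \eqref{eq:AV}.
\end{proof}

\section{Proof of the basic lemma}\label{sec:basic}

We first show that if $r_1,r_2,r_3\in[-1,1]$ are at mutual distance at least $\ell$, then for $T\ge0$,
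\begin{equation}\label{eq:hermite}
\|qv\|\ll e^{-T}\ell^{-2\Lambda}\max_i\|b(T)u(r_i\be_S)v\|.
\end{equation}
It suffices to treat an irreducible $Q_S$-module of highest weight $\lambda\ge1$. Realize it as the polynomials $f(y)$ of degree at most $2\lambda$, with $u(r\be_S)f(y)=f(y+r)$ and with $y^j$ of weight $\lambda-j$. The derivatives of $f$ of order less than $\lambda$ at $r_i$ are coordinates of positive weight. So they are $O(e^{-T})$ times the maximum in \eqref{eq:hermite}. These are $3\lambda\ge2\lambda+1$ Hermite interpolation conditions, and Newton's formula gives \eqref{eq:hermite}.

\begin{proof}[Proof of Lemma \ref{lem:basic}]
(1) The first assertion follows from \eqref{eq:hermite}, since $Q_S$ fixes the $V^0$-component. It holds equally with $[0,1]$ replaced by any subinterval of $[-1,1]$ of length at least $\frac12$. If $e^T\omega_\sigma\le1$, then \eqref{eq:local} shows that $g_{\sigma+T}(s')$ is a bounded element times $b(T)u(r\be_S)g_\sigma(s)$. This gives the second assertion.

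(2) Let the set have measure $3\ell e^{-\sigma}$. We may assume that $\ell>\omega_\sigma$. Choose $s_-<s_0<s_+$ in the set, with gaps at least $\ell e^{-\sigma}$. Put $r_\pm=e^\sigma(s_\pm-s_0)$ and $v'=v_\sigma(s_0)$. Let $\xi_\pm$ be given by \eqref{eq:local} with $s=s_0$ and $s'=s_\pm$. Then
\[\|b(T)v'\|\le R,\qquad\|b(T)u(\xi_\pm)v'\|\ll R .\]

We straighten these three points by a M\"obius map, working in $\prod_{i\in S}H_i$. Put
\[\chi=\frac{\xi_+^{-1}-\xi_-^{-1}}{r_+^{-1}-r_-^{-1}},\qquad\zeta=\xi_+^{-1}-\frac\chi{r_+}=\xi_-^{-1}-\frac\chi{r_-}.\]
We have $r_\pm\xi_\pm^{-1}=\be_S+O(\omega_\sigma)$. Since $r_-<0<r_+$, the vector $\chi$ is a convex combination of these two vectors. Hence $\chi=\be_S+O(\omega_\sigma)$ and $\zeta=O(\omega_\sigma/\ell)$. Choose $z\in Z$ within $O(\omega_\sigma)$ of the identity with $z^{-1}\cdot\be_S=\chi^{-1}$, and put $h=zu^-(\zeta)\in P^-$. By \eqref{eq:mob},
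\begin{equation}\label{eq:straight}
u(r_\pm\be_S)h\in P^-u(\xi_\pm).
\end{equation}
The $P^-$-factors here are bounded, and they stay bounded under conjugation by $b(T)$. So $\|b(T)u(r\be_S)hv'\|\ll R$ for $r=r_-,0,r_+$. By \eqref{eq:hermite},
\[\kappa\le\|qv'\|\le\|v'-hv'\|+\|qhv'\|\ll R\omega_\sigma/\ell+Re^{-T}\ell^{-2\Lambda}.\]
Therefore $\ell\ll R\omega_\sigma/\kappa$ or $\ell\ll(Re^{-T}/\kappa)^c$.

(3) Choose $s_-<s_0<s_+$ in the set, very close together. Put $r_\pm=s_\pm-s_0$, $\xi_\pm=z(s_0)\cdot(\varphi(s_\pm)-\varphi(s_0))$ and $v'=v_0(s_0)$. The same construction gives $h=zu^-(\zeta)$ satisfying \eqref{eq:straight}. Since $P^-$ preserves $V^{\le0}$, we have $u(r\be)hv'\in V^{\le0}$ for three values of $r$. Letting $T\to\infty$ in \eqref{eq:hermite} gives $hv'\in V^0$. So $u^-(\zeta)v'=z^{-1}hv'$ has weight zero. It differs from $v'\in V^{\le0}$ by a sum of vectors of negative weight, so it is the weight zero component of $v'$.
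\end{proof}

\section{Normal subgroups}\label{sec:normal}

In this section we assume that
\begin{equation}\label{eq:hyp}
\text{for almost every $s\in I$, the orbit $F_m\,hu(\varphi(s))x$ is dense for all $h\in P^-$.}
\end{equation}
Let $\fr n_j$ be the ideal of $\fr g$ generated by $\fr f_j$.

\begin{proposition}\label{prop:ideal}
If $L\in\cL$ and $\nu_j(\pi(N(L,F_j')))>0$, then $\fr l\supset\fr n_j$.
\end{proposition}
\begin{proof}
For $j=m$, Proposition \ref{prop:back}(2) and \eqref{eq:hyp} give $L=G$. Now let $j<m$, and assume the statement for $j+1$.

For $y=g\Gamma$, write $\overline{F_jy}=L(y)y$ and $\overline{F'_{j+1}y}=L'(y)y$, with connected groups as in Theorem \ref{thm:ratner}. By the induction hypothesis and the countability of $\cL$, we have $\fr l'(y)\supset\fr n_{j+1}$ for $\nu_{j+1}$-almost every $y$.

The group $W_{j+1}$ normalizes $F_j$. So the Borel map $y\mapsto\fr l(y)$ to the Grassmannian is $W_{j+1}$-equivariant. A point of a Grassmannian that is recurrent under a unipotent one-parameter group is fixed by it. By Lemma \ref{lem:inv} and Poincar\'e recurrence, $W_{j+1}$ normalizes $L(y)$ for almost every $y$.

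For such $y$, write $L(y)=gL_0g^{-1}$ with $L_0\in\cL$. The group $F'_{j+1}$ normalizes $L(y)$ and is generated by unipotent elements, so it fixes $gp_{L_0}$. Since $\Gamma p_{L_0}$ is closed, every $l\in L'(y)$ satisfies $l^{-1}gp_{L_0}\in g\Gamma p_{L_0}$. This set is discrete and $L'(y)$ is connected, so $L'(y)$ fixes $gp_{L_0}$. In particular $\fr n_{j+1}$ normalizes $\fr l(y)$.

Thus $\fr l(y)$ contains the ideal $\fr i$ of $\fr n_{j+1}$ generated by $\fr f_j$. Since $\fr f_j$ is perfect, $\fr i=[\fr i,\fr i]$. Hence
\[[\fr g,\fr i]\subset[[\fr g,\fr i],\fr i]\subset[\fr n_{j+1},\fr i]\subset\fr i,\]
and so $\fr i=\fr n_j$. We have shown that $\fr l(y)\supset\fr n_j$ almost everywhere. Consequently $\nu_{j+1}(\pi(N(L,F_j)))=0$ unless $\fr l\supset\fr n_j$. Proposition \ref{prop:back}(1) completes the induction.
\end{proof}

\begin{proposition}\label{prop:equi}
Assume \eqref{eq:hyp}, and \textup{(a)} with $p$ large enough or \textup{(b)}. Then the translates of $\varphi$ by $a(\bt)$ equidistribute along every adapted sequence.
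\end{proposition}
\begin{proof}
We prove that $\nu_1=|I|\mu_G$ by induction on $k$. For $k=0$ the space $X$ is a point.

Let $N_1$ be the normal subgroup generated by the conjugates of $F_1$. By Theorem \ref{thm:ratner} there is a smallest $G_1\in\cL$ containing $N_1$, and $\Gamma$ normalizes it. The map $g\Gamma\mapsto\mathrm{Ad}(g)\fr g_1$ is therefore well defined and continuous. By Poincar\'e recurrence for $\mu_G$, every unipotent one-parameter subgroup of $H$ fixes all its values. So the map is constant on the dense set $Hx$, and $G_1$ is normal in $G$.

By Theorem \ref{thm:ratner} and Proposition \ref{prop:ideal}, almost every $W_1$-ergodic component of $\nu_1$ is the homogeneous measure on a set $gL\Gamma$ with $L\supset N_1$, hence $L\supset G_1$. Therefore $\nu_1$ is $G_1$-invariant.

The image $\bar\Gamma$ of $\Gamma$ in $\bar G=G/G_1$ is a lattice. The group $H\cap G_1$ is a product of factors of $H$, including those indexed by $B_1$. So the image $\bar H$ of $H$ has fewer than $k$ factors. Hypothesis \eqref{eq:hyp} passes to $\bar G/\bar\Gamma$, with the induced partition, and so does compactness. The group $G_1$ depends only on the set $B_1$, so in case (a) we may take $p$ large enough for all these quotients. By induction and Corollary \ref{cor:tight}, $\nu_1$ projects to a $\bar G$-invariant measure. Being $G_1$-invariant, it equals $|I|\mu_G$.

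The same argument applies to every subinterval of $I$. Cut $I$ into intervals on which $z(s)$ is almost constant. The invariance of $\mu_G$ and the uniform continuity of test functions then allow us to remove the factor $z(s)$.
\end{proof}

\section{Hyperbolic manifolds}\label{sec:hyp}

Let $G=H=\SO(n,1)^\circ$; we may take $\eta=1$. Let $K$ be a maximal compact subgroup. Identify $K\backslash H$ with the upper half-space $\HH^n$ so that $Ka(t)u(\xi)=(\xi,e^{-t})$.

A proper connected subgroup of $H$ either fixes a point of $\overline{\HH^n}$ or preserves a proper totally geodesic subspace \cite{DO}. This gives the familiar description, used in \cite{S1,S2}, of the nontrivial proper groups $L\in\cL$. There are two types.
\begin{itemize}
\item $L$ fixes a parabolic point of $\Gamma$ and preserves the horospheres there. Then $\Sigma_L=\emptyset$.
\item $L$ preserves a subspace $\HH^d$, $2\le d<n$, whose image in $\HH^n/\Gamma$ has finite volume, and $L$ contains the corresponding $\SO(d,1)^\circ$. Then $\Sigma_L$ is the sphere or affine subspace bounding $\HH^d$.
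\end{itemize}

\subsection{The Dini condition is sufficient}
Fix a $\Gamma$-invariant family of disjoint horoballs at the parabolic points, with cocompact complement. The \emph{depth} of a point is its distance to that complement. We claim that for $0<y\le1$ and $D\ge0$,
\begin{equation}\label{eq:depth}
|\{s\in I:(\varphi(s),y)\text{ has depth}>D\}|\ll e^{-D/2}.
\end{equation}
We may assume that $D$ is large, and then only horoballs of bounded Euclidean diameter $\Delta$ matter. In such a horoball, based at $\xi_*$, depth at least $D$ means $|\xi-\xi_*|^2+y^2\le e^{-D}\Delta y$. The corresponding set of $s$ has measure $\ll e^{-D/2}\sqrt{\Delta y}$. If it is nonempty, then $(\varphi(s),y)$ lies in the horoball for a set of $s$ of measure $\gg\sqrt{\Delta y}$. Since the horoballs are disjoint, \eqref{eq:depth} follows.

\begin{lemma}\label{lem:spheres}
Let $L$ be of the second type, and let $\cS$ be the $\Gamma$-orbit of $\Sigma_L$. Let $R\ge1$, let $\sigma_0$ be a large integer, and let $\beta>0$ be small. For every $t$, the set of $s$ such that $\varphi(s)$ is within $Re^{-t}$ of a sphere in $\cS$ with radius in $[e^{-t}/\beta,e^{-\sigma_0}]$ has measure
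\[\ll_{L,R}\ \sum_{\sigma\ge\sigma_0}\omega_\sigma+\beta^{1/8n}.\]
\end{lemma}
\begin{proof}
Fix an integer $\sigma\in[\sigma_0,t-\log(1/\beta)]$, put $T=t-\sigma$, and consider the spheres with radius in $[e^{-\sigma-1},e^{-\sigma}]$. It suffices to bound their contribution by $O(\omega_\sigma+e^{-T/8n})$.

Let $J$ be a $\sigma$-interval and $s_J\in J$. After rescaling, the arc over $J$ becomes a curve $\xi(r)$, defined on an interval $[0,r_1]$ with $r_1\asymp1$, such that $\xi'=\be+O(\omega_\sigma)$. The relevant spheres have radius $\asymp1$ and pass within $O(e^{-T})$ of it. Put $\lambda=C\omega_\sigma+e^{-T/2}$, with $C$ a large constant.

\emph{One sphere.} A sphere $\Sigma$ with centre $o$ and radius $\varrho$ is the zero set of a map $\mathbf F$, whose coordinates are $|\xi-o|^2-\varrho^2$ and the coordinates of $\xi-o$ normal to the affine span of $\Sigma$. We have
\[\tfrac d{dr}\mathbf F(\xi(r))=\mathbf G(r)+O(\omega_\sigma),\qquad\text{where }\mathbf G(r)=\tfrac d{dr}\mathbf F(\xi(0)+r\be).\]
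The function $\mathbf G$ is affine, and its first coordinate has slope $2$. Call a parameter $r$ with $\dist(\xi(r),\Sigma)\ll e^{-T}$ \emph{tangential} if $|\mathbf G(r)|\le\lambda$, and \emph{transversal} otherwise.

The transversal parameters are covered by $O(1)$ intervals, on each of which some coordinate of $\mathbf F\circ\xi$ is monotone with derivative $\gg e^{-T/2}$ in absolute value. So they have measure $O(e^{-T/2})$. The tangential parameters have measure $O(\lambda)$. At each of them, $\be$ is within $O(\lambda)$ of the tangent space of $\Sigma$ at the nearest point.

\emph{All spheres.} The convex hulls of the relevant spheres pass within bounded distance of $(\varphi(s_J),e^{-\sigma})$. Let $D_J$ be the depth of this point. If $D_J$ is at most a suitable constant $D_0$, there are $O(1)$ relevant spheres. Now suppose that $D_J>D_0$. Outside a compact set, the image of $\HH^d$ consists of finitely many cusps. So all relevant spheres pass through the base point $\xi_*$ of the horoball, and they lie in $O(1)$ orbits of the group of parabolic translations in $\Gamma$ fixing $\xi_*$. Hence there are $O(e^{nD_J})$ of them, with only $O(1)$ different tangent spaces at $\xi_*$.

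We claim that the tangential parameters of all spheres with a given tangent space $\Pi$ at $\xi_*$ together have measure $O(\lambda)$. Move $\xi_*$ to $0$, and write $\perp$ for the projection to $\Pi^\perp$. These spheres have equations $\xi^\perp=|\xi|^2\mathbf c$, with $\mathbf c\in\Pi^\perp$ and $|\mathbf c|\asymp1$. Reparametrize the curve as $\xi=r\be+\mathbf d(r)$, with $\mathbf d\perp\be$ and $|\mathbf d'|\ll\omega_\sigma$. At a tangential parameter,
\begin{equation}\label{eq:tang}
\xi^\perp=|\xi|^2\mathbf c+O(e^{-T}),\qquad\be^\perp=2r\mathbf c+O(\lambda).
\end{equation}
Discard the parameters with $|r|\le C'\lambda$, for a large constant $C'$. The remaining tangential parameters, if there are any, satisfy $|r|\asymp\mu:=|\be^\perp|\gg\lambda$. At all of them $\mathbf d(r)=\mathbf d_0+O(\lambda\mu)$, for one bounded vector $\mathbf d_0$. Pair both equations in \eqref{eq:tang} with $\mathbf n=\be^\perp/\mu$ and eliminate $\langle\mathbf c,\mathbf n\rangle$. Using $e^{-T}\le\lambda^2\ll\lambda\mu$, we obtain
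\[\psi(r):=\frac\mu2\Big(r-\frac{|\mathbf d_0|^2}r\Big)+\langle\mathbf d_0,\mathbf n\rangle=O\Big(\lambda\,\frac{\mu^2+|\mathbf d_0|^2}\mu\Big).\]
The function $\psi$ does not depend on the sphere. On each of the two intervals $\pm r\asymp\mu$ we have $\psi'\asymp(\mu^2+|\mathbf d_0|^2)/\mu$. This proves the claim.

Thus an interval $J$ with $D_J\le\max(D_0,T/4n)$ contributes $O((\lambda+e^{-T/4})|J|)$. By \eqref{eq:depth}, the other intervals of a partition of $I$ have total length $O(e^{-T/8n})$.
\end{proof}

\begin{proposition}\label{prop:hyp}
In case \textup{(c)}, \eqref{eq:crit} implies \eqref{eq:equi}.
\end{proposition}
\begin{proof}
Here $g_t(s)=z(s)a(t)u(\varphi(s))$. A limit measure $\nu_1$ has mass $|I|$ by \eqref{eq:depth}, and it is $W_1$-invariant. As in Proposition \ref{prop:equi}, it suffices to show that it is $G$-invariant. Suppose it is not. By Theorem \ref{thm:ratner} there are a proper $L\in\cL$, a compact $\Omega\subset N(L,W_1)$ and $\eps>0$ with $\nu_1(\pi(\Omega))>\eps$.

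Suppose $L$ fixes a parabolic point $\xi_*$. For $g\in\Omega$ the point $\xi_*g^{-1}$ is fixed by $W_1$, so it is $\infty$. Hence, for each $T$, the point $Ka(-T)g$ has depth at least $T-O(1)$ for all $g$ close enough to $\Omega$. Applying \eqref{eq:depth} at time $t-T$ gives $\eps\ll e^{-T/2}$, which is false for large $T$.

Suppose $L$ is of the second type. For $g\in\Omega$ the sphere $\Sigma_Lg^{-1}$ is $W_1$-invariant, so it is an affine subspace, at bounded distance from $0$. Also $\Sigma g_t(s)^{-1}=z(s)\cdot e^t(\Sigma-\varphi(s))$ for any sphere $\Sigma$. So there is $R$ such that, for every $\beta>0$ and all large $t$ in our sequence, the following holds on a set of $s$ of measure at least $\eps$: the point $\varphi(s)$ is within $Re^{-t}$ of a member of $\cS$ whose radius, possibly infinite, is at least $e^{-t}/\beta$.

Only finitely many members of $\cS$ with radius greater than $e^{-\sigma_0}$ meet a given bounded set. By \eqref{eq:crit}, they contribute $o(1)$ as $t\to\infty$. Lemma \ref{lem:spheres} now gives $\eps\ll\sum_{\sigma\ge\sigma_0}\omega_\sigma+\beta^{1/8n}$. This is false for large $\sigma_0$ and small $\beta$.
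\end{proof}

\subsection{The Dini condition is necessary}
Let $\Gamma=\PSL_2(\Z[i])$ and let $\omega$ be a modulus that is not Dini. Let $\cS$ be the $\Gamma$-orbit of the real line. The hulls of these circles project to the modular surface $Y$, a closed null subset of $\HH^3/\Gamma$. The family $\cS$ contains $\R+i$. So it contains the Ford circles, which are tangent to $\R$ at the reduced fractions $m/d$ and have radius $1/(2d^2)$. We will make a curve switch repeatedly from a circle in $\cS$ to smaller circles tangent to it.

\begin{lemma}\label{lem:switch}
Let $f$ be a function on a compact interval $J$ whose graph is an arc of a circle in $\cS$ without vertical tangents, and let $0<\eps<1$. There is $g\in C^1(\R)$, supported in $J$, with
\[|g|\le\eps,\qquad|g'|\le\eps,\qquad|g'(s)-g'(s')|\le\eps\,\omega(|s-s'|),\]
and there are countably many disjoint compact intervals $J'\subset J$, of length at most $\eps$ and covering almost all of $J$, with the following property. Let $J''\subset J'$ be the concentric interval of length $(1-\eps)|J'|$. Over $J''$, the graph of $f+g$ lies on a circle in $\cS$ of radius at most $\eps$. Over each component of $J'\setminus J''$, it is an analytic arc lying on no circle or line.
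\end{lemma}
\begin{proof}
Constants here depend on $f$ and $\eps$. The arc is the image of a compact interval $J_0\subset\R$ under an element of $\Gamma$. For $m/d\in J_0$ with $d$ large, the image of the Ford circle touches the arc at a point with abscissa $s_{m/d}$, and has radius $\asymp d^{-2}$. On an interval of length $\asymp d^{-2}$ about $s_{m/d}$ it is the graph of $f+f_{m/d}$. Here $f_{m/d}$ and its derivative vanish at $s_{m/d}$, and $|f_{m/d}''|\asymp d^2$.

Let $\kappa>0$ be small, and put $\ell_d=\kappa d^{-2}\omega(d^{-4})$. Since $\omega$ is not Dini, $\sum_dd\,\ell_d=\infty$. The map $m/d\mapsto s_{m/d}$ extends to a bi-Lipschitz map $J_0\to J$. By Khintchine's theorem, almost every $s\in J$ lies in infinitely many of the intervals $[s_{m/d}-\ell_d,s_{m/d}+\ell_d]$. By the Borel--Cantelli lemma, this remains true after we discard all $d$ with $\ell_d<d^{-4}$. Vitali's covering theorem gives a disjoint subfamily inside $J$ that covers almost all of $J$, with all $d$ as large as we wish.

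Let $\chi$ be a $C^2$ function that equals $1$ on $[\eps-1,1-\eps]$, vanishes outside $[-1,1]$, and is polynomial on the two remaining intervals. On each chosen interval put $g(s)=\chi((s-s_{m/d})/\ell_d)f_{m/d}(s)$, and put $g=0$ elsewhere. Since $\ell_d\ge d^{-4}$, on that interval
\[|g'|\ll d^2\ell_d\le\kappa\,\omega(\ell_d),\qquad|g''|\ll d^2\le\kappa\,\omega(\ell_d)/\ell_d .\]
By concavity, the derivative of each bump has modulus $O(\kappa\omega)$. The supports are disjoint, so the same holds for $g'$. Taking $\kappa$ small gives the required bounds. Finally, at the outer endpoint of a component of $J'\setminus J''$, the functions $f+g$ and $f$ have the same $2$-jet. A circle is determined by a $2$-jet, and $g\not\equiv0$ on the component. So this arc lies on no circle or line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Start with $f_0=0$ and $\mathcal J_0=\{[0,1]\}$. Suppose we have $f_l$ and a countable family $\mathcal J_l$ of disjoint compact intervals, over each of which the graph of $f_l$ lies on a circle in $\cS$. Choose $t_l\ge l$, with $t_l\ge t_{l-1}$ if $l\ge1$, so that the intervals whose circle has radius less than $le^{-t_l}$ have total length at most $\frac14$. Apply Lemma \ref{lem:switch} to each $J\in\mathcal J_l$ with
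\[\eps=2^{-l-3}\min(|J|^3,e^{-t_l}).\]
Let $f_{l+1}$ be $f_l$ plus all the resulting functions $g$, and let $\mathcal J_{l+1}$ consist of all the intervals $J''$.

The $f_l$ converge to a function $f$ of class $C^{1,\omega}$, and
\begin{equation}\label{eq:tail}
|f-f_l|\le2^{-l}\min(|J|^3,e^{-t_l})\qquad\text{on each }J\in\mathcal J_l .
\end{equation}
Put $\varphi(s)=s+if(s)$. The set $E=\bigcap_l\bigcup_{J\in\mathcal J_l}J$ has measure at least $\frac34$.

Let $\Sigma$ be a circle or line. Up to a null set, $[0,1]\setminus E$ is a countable union of intervals over which $\varphi$ is an analytic arc not contained in $\Sigma$. So $\varphi^{-1}(\Sigma)\setminus E$ is null. Suppose that $s_0\in E$ is a density point of $\varphi^{-1}(\Sigma)$. Then $\Sigma$ is tangent to $\varphi$ at $\varphi(s_0)$, so near that point it is the graph of a smooth function. For large $l$, the interval $J\in\mathcal J_l$ containing $s_0$ contains three points of $\varphi^{-1}(\Sigma)$ with gaps at least $|J|/4$. The second divided difference of $f$ at these points is bounded independently of $l$, because they lie on $\Sigma$. But $|f_l''|\ge2^l$ on $J$, so by \eqref{eq:tail} this divided difference is at least $2^{l-1}-O(1)$ in absolute value. This is a contradiction. Hence $\varphi^{-1}(\Sigma)$ is null, and \eqref{eq:crit} follows from the description of the sets $\Sigma_L$.

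For a set of $s\in E$ of measure at least $\frac12$, the point $\varphi(s)$ is within $2^{-l}e^{-t_l}$ of a circle in $\cS$ with radius $\varrho\ge le^{-t_l}$. If $o$ is its centre, the hyperbolic distance from a point $(\xi,y)$ to its hull has hyperbolic sine
\[\frac{\big||\xi-o|^2+y^2-\varrho^2\big|}{2\varrho y}.\]
For $(\xi,y)=(\varphi(s),e^{-t_l})$ this is $O(1/l)$. So at time $t_l$, at least half of the translated curve projects to within $O(1/l)$ of the closed null set $Y$. Therefore \eqref{eq:equi} fails.
\end{proof}

\section{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:crit}. Case (c) is Proposition \ref{prop:hyp}. In cases (a) and (b), group the indices by equal weights, in decreasing order. Every sequence $t\eta$ with $t\to\infty$ is then adapted, and $A\subset F_m$. Suppose that $h\in P^-$ and $F_mhu(\varphi(s))x$ is not dense. By Theorem \ref{thm:ratner}, $hu(\varphi(s))\in N(L,F_m)$ for some $L\in\cL\setminus\{G\}$. Since $Z$ centralizes $A$, we get $\varphi(s)\in\Sigma_L$. As $\cL$ is countable, \eqref{eq:hyp} holds, and Proposition \ref{prop:equi} gives \eqref{eq:equi}.

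Conversely, suppose that \eqref{eq:crit} fails for $L$. Put $N=\{g\in G:A\subset gLg^{-1}\}$. If $N=G$, then $L$ contains the normal closure of $A$, hence $H$. Since $Hx$ is dense, this would force $L=G$. So $N$ is a proper analytic subset of $G$, and $\mu_G(\pi(N))=0$.

There are a compact $\Omega\subset N$ and a set $E$ of positive measure such that $U^-u(\varphi(s))$ meets $\Omega$ for every $s\in E$, with the $U^-$-factor in a fixed compact set. The set $\Omega Lx\subset\pi(N)$ is closed, null and $A$-invariant. The points $a(t\eta)u(\varphi(s))x$, $s\in E$, approach it uniformly. Choose $f\in C_c(X)$ supported away from this set, with $0\le f\le1$ and $\int f\,d\mu_G>1-|E|/|I|$. Then \eqref{eq:equi} fails for $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Assume (i), and assume that the sets in (ii) are null for all $i\ne j$ with $n_i=n_j$ that lie in a common block of a given partition. We verify \eqref{eq:hyp}. Fix $L\in\cL\setminus\{G\}$. Let $E$ be the set of $s$ for which $g_s=hu(\varphi(s))\in N(L,F_m)$ for some $h\in P^-$. It suffices to show that $E$ is null. The algebra $\fr k=\fr l\cap\fr h$ is a proper subalgebra of $\fr h$, and it contains $\mathrm{Ad}(g_s^{-1})\fr f_m$ for all $s\in E$.

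Suppose that the projection of $\fr k$ to some $\fr h_i$ is not onto. By \cite{DO} it preserves a proper nonzero subspace $V'\subset\R^{n_i,1}$. For $s\in E$, the projection of $g_s^{-1}F_mg_s$ acts irreducibly on a three-dimensional subspace containing the null line of $\varphi_i(s)$, and acts trivially on its orthogonal complement. That subspace lies in $V'$ or in $V'^\perp$. So $\varphi_i(E)$ lies in the union of two spheres or hyperplanes, and $E$ is null by (i).

Otherwise $\fr k$ projects onto each simple factor. By Goursat's lemma, its projection to some $\fr h_i\oplus\fr h_j$ is the graph of an isomorphism. Then $n_i=n_j$, and the isomorphism is induced by a M\"obius map $M$. If $E\ne\emptyset$, then $i$ and $j$ lie in the same block $B$, since otherwise the graph would contain a nonzero element of $\fr h_i$. Comparing the attracting fixed points of the two components of $g_s^{-1}b_B(1)g_s$ gives $\varphi_j(s)=M\varphi_i(s)$ for $s\in E$. So $E$ is null.

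Proposition \ref{prop:equi} now shows that (i) and (ii) are sufficient. It also gives the last assertion of the corollary. Indeed, any sequence with $\min_it_i\to\infty$ has a subsequence that is the sum of an adapted sequence and a convergent one.

For necessity, take $G=H$ and $\Gamma=\prod_i\Gamma_i$. If (i) fails for $\Sigma$, then $n_i\ge3$, by regularity. Let $\Gamma_i$ be a conjugate of $\SO(n_i,1)^\circ\cap\mathrm{SL}_{n_i+1}(\Z)$ for which $\Sigma$ bounds a hyperplane with image of finite volume. Let $L$ be the connected stabilizer of $\Sigma$ times the other factors. If (ii) fails, let $\iota:H_i\to H_j$ be the isomorphism induced by $M$, and take $\Gamma_j=\iota(\Gamma_i)$. Let $L$ be the graph of $\iota$ times the other factors. In both cases $L\in\cL\setminus\{G\}$ violates \eqref{eq:crit}, so \eqref{eq:equi} fails by Theorem \ref{thm:main}.
\end{proof}

\end{document}
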